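\documentclass{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate,hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Y}{\mathscr Y}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathbb G}
\newcommand{\X}{\mathbb X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\renewcommand{\O}{\mathcal O}
\newcommand{\wh}{\widehat}
\newcommand{\wtOm}{\widetilde\Omega}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\vv}{\mathrm v}
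\newcommand{\isom}{\xrightarrow{\sim}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Higgs}{Higgs}
\DeclareMathOperator{\HTlog}{HTlog}
\DeclareMathOperator{\Pic}{Pic}

\title{$p$-adic Simpson correspondences with coefficients in stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a smooth proper rigid space, Heuer, Werner and Zhang matched v-topological $G$-torsors with $G$-Higgs bundles when $G$ is commutative and locally $p$-divisible, or linear algebraic. We extend this from $BG$ to all algebraic stacks locally of finite type with separated quasi-compact diagonal. This covers torsors under non-constant and non-affine group schemes. We also treat quotient stacks by locally $p$-divisible rigid groups, which need not be commutative and may have any group of components. Finally, we show that for analytic families of groups, surjectivity of the logarithm does not guarantee a correspondence.
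\end{abstract}
\maketitle

\section{Introduction}
Fix a complete algebraically closed extension $K$ of $\Q_p$ and a smooth proper rigid space $X$ over $K$. For a rigid group $G$, a $p$-adic Simpson correspondence is an equivalence
\begin{equation}\label{eq:G}
\{\text{$G$-torsors on $X_\vv$}\}\isom\{\text{$G$-Higgs bundles on $X$}\}.
\end{equation}
Heuer, Werner and Zhang ask for which $G$ it exists \cite[Question 1.2]{HWZ}. Their main theorem \cite[Theorem 1.4(i)]{HWZ} constructs it when $G$ is commutative and locally $p$-divisible.

A $G$-torsor is a morphism to the stack $BG$, and a Higgs field is a commuting family of infinitesimal automorphisms of this morphism. So both sides of \eqref{eq:G} make sense for any rigid Artin stack $\Y$. On the left we get the groupoid $\Y(X_\vv)$ of morphisms from $X$ to the v-stack of $\Y$. On the right we get the groupoid $\Higgs_\Y(X)$ of pairs
\[
y\colon X\to \Y,\qquad \theta\in H^0(X,\Lie\Aut(y)\otimes\Omega^1_X(-1)),\qquad \theta\wedge\theta=0.
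\]
\begin{Question}\label{q}
For which stacks $\Y$ is there a $p$-adic Simpson correspondence $\Y(X_\vv)\isom\Higgs_\Y(X)$?
\end{Question}
The new difficulty is that $\Aut(y)$ varies over $X$, and need be neither affine nor flat.

\subsection{Previous results}
\subsubsection{Linear algebraic groups}
For $\GL_n$, the correspondence is due to Faltings \cite{Fal} on curves and to Heuer \cite{H4} in general. It passes to linear algebraic groups by Tannaka duality \cite[\S3]{HWZ}. Heuer--Xu \cite{HX} refine it to moduli stacks for reductive groups on curves. More recently, v-vector bundles have been described as Higgs bundles twisted by a gerbe, see \cite{Bha} and \cite{ALRS}. Linear representations do not detect non-affine stabilisers, so these results do not settle Question~\ref{q}.

\subsubsection{Commutative groups}
Gerth \cite{Ger} extends the Hodge--Tate decomposition behind \cite[Theorem 1.4]{HWZ} to all cohomological degrees, and to a class of ``admissible'' smooth commutative groups over $X$.

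\subsubsection{Local results}
For constant rigid groups there is a local correspondence \cite{H3}. Moreover, v-torsors under them carry a canonical Higgs field, by Rodr\'iguez Camargo \cite{RC} for $\GL_n$ and by \cite{HX} in general.

\subsection{The main result}
For a rigid group $G$ with Lie algebra $\g$, let $\wh G\subseteq G$ be the open subspace of points with $g^{p^n}\to1$. It carries the morphism $\log\colon\wh G\to\g$, $g\mapsto p^{-n}\log(g^{p^n})$ for $n\gg0$. We call $G$ \emph{locally $p$-divisible} if the logarithm of its identity component $G^\circ$ is surjective for the \'etale topology. This includes the commutative groups of that name in \cite{HWZ}.

\begin{Theorem}\label{t:main}
Let $X$ be a smooth proper rigid space over $K$. Let $\Y$ be either
\begin{enumerate}[(a)]
\item the analytification of an algebraic stack locally of finite type over $K$ with separated and quasi-compact diagonal, or
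\item the quotient $[Y/G]$ of a separated rigid space by a locally $p$-divisible rigid group.
\end{enumerate}
Then a flat $B^+_{\mathrm{dR}}/\xi^2$-lift $\X$ of $X$ and an exponential for $K$ determine an equivalence
\[\Y(X_\vv)\isom\Higgs_\Y(X),\]
natural in $\Y$ and in $(X,\X)$.
\end{Theorem}

The choices are those of \cite{HWZ}. Their Theorem 1.4(i) is the case $\Y=BG$ of (b) with $G$ commutative. Their theorem on linear algebraic groups is a case of (a). For principal bundles we obtain:

\begin{Corollary}\label{c:main}
The same choices determine an equivalence between $\mathcal G$-torsors on $X_\vv$ and $\mathcal G$-Higgs bundles on $X$ in the following cases.
\begin{enumerate}
\item $\mathcal G$ is a smooth separated group scheme of finite type over a $K$-scheme $S$ of finite type, pulled back along any morphism $X\to S^\an$.
\item $\mathcal G$ is any locally $p$-divisible rigid group over $K$.
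\end{enumerate}
\end{Corollary}
Part (1) allows groups that degenerate, such as N\'eron models and parahoric group schemes. Part (2) puts no condition on $\pi_0(\mathcal G)$. For instance, it applies to $A^n\rtimes\GL_n(\Z)$ for an abeloid variety $A$. We do not study which Higgs objects come from representations of $\pi_1^\et(X)$.

\subsection{A counter-example}
One would like to replace (a) and (b) by the single condition that all stabilisers of $\Y$ are locally $p$-divisible. This is impossible, already for commutative stabilisers.

\begin{Theorem}\label{t:counter}
There are a smooth projective surface $X$ and an open subgroup $\mathcal G$ of an abelian scheme over $X$ such that $\log\colon\wh{\mathcal G}\to\Lie\mathcal G$ is \'etale and surjective, but the map
\[\HTlog\colon H^1_\vv(X,\mathcal G)\to H^0(X,\Lie\mathcal G\otimes\Omega^1_X(-1))\]
given by the canonical Higgs field is not surjective.
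\end{Theorem}
So no correspondence for $B\mathcal G$ can be compatible with the local one.

\subsection{Strategy}
A Higgs field is an action of a small neighbourhood of the zero section in the twisted tangent bundle $T$. We show that objects of $\Y(X_\vv)$ carry such an action too (\S\ref{s:local}). Suppose that the action extends to an \'etale cover $\A\to T$ whose kernel is a union of Zariski-constructible sheaves. Proper base change and the exponential then lift the Higgs--Tate torsor of $\X$ to an $\A$-torsor. Twisting by this torsor gives the correspondence (\S\ref{s:exp}). We construct $\A$ in case (a) in \S\ref{s:alg} and in case (b) in \S\ref{s:groups}.

Exponentiating in a moduli space of rigidified torsors is the method of Faltings \cite{Fal} and Heuer \cite{H4}, who use line bundles on spectral covers. Twisting by torsors under a commutative relative group appears in \cite{HX}; see also \cite{AGT2} for twisting of Higgs modules. The covers $\A$ take the place of spectral covers, which are not available here.

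\subsection*{Notations and conventions}
\begin{itemize}
\item Rigid spaces are adic spaces locally of finite type over $\Spa(K,\O_K)$. Geometric points are written $\Spa(C,C^+)$. We use freely that $\nu_*\O=\O$ for $\nu\colon U_\vv\to U_\et$ if $U$ is smooth. Thus morphisms from $U$ to a rigid space can be computed on diamonds.
\item The \emph{identity theorem} says that a Zariski-closed subset of a connected smooth rigid space is everything if it has non-empty interior.
\item For smooth $U$ we set $\wtOm=R^1\nu_*\O=\Omega^1_U(-1)$. Its dual, viewed as a vector group over $U$, is denoted by $T$.
\item An exponential for $K$ is a homomorphism $\Exp\colon K\to1+\mathfrak m_K$ that splits $\log$ and agrees with $\exp$ on $p^2\mathfrak m_K$.
\item From \cite{Sch2} we use that $\O^+$ is almost v-acyclic on affinoid perfectoids (Proposition 8.8), that separated \'etale morphisms descend (Proposition 10.11, Lemma 15.6), and that \'etale sheaves have the same \'etale and v-cohomology (Propositions 14.7, 14.8).
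\item An \'etale sheaf is \emph{Zariski-constructible} if it is finite locally constant along a locally finite stratification by Zariski locally closed subsets. For sheaves of $\Z/p^n$-modules this property is \'etale-local \cite[Theorem 3.5]{BH}. For such a sheaf $F$ on a proper $X$, and the projection $\pi\colon X\times S\to S$ to a rigid space, $R^i\pi_*F$ is the constant sheaf $H^i(X,F)$ by proper base change \cite[Theorem 3.15]{BH}.
\end{itemize}

\section{Rigid stacks and Higgs objects}
In this section and the next, $X$ is any smooth rigid space.

\subsection{Rigid stacks}
\begin{Definition}
A \emph{rigid stack} is the \'etale quotient stack $\Y=[Y/R]$ of a groupoid $s,t\colon R\rightrightarrows Y$ in rigid spaces, with $s,t$ smooth and $R\to Y\times Y$ separated. We write $\Y(X)$ for its sections over $X$, and $\Y(X_\vv)$ for the sections of the quotient formed in v-stacks.
\end{Definition}
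The groupoid $\Y(X)$ is the full subcategory of $\Y(X_\vv)$ of objects that lift to $Y$ \'etale-locally. For $y,y'\in Y(X)$, the sheaf $\Isom(y,y')$ is a rigid space separated over $X$. An algebraic stack as in Theorem~\ref{t:main}(a) has a presentation in which $Y$ is a disjoint union of affine schemes and $R$ is a separated algebraic space. By \cite{CT} we can analytify this groupoid, which gives a rigid stack.

We will need coordinates near the identity section. Refine the atlas so that $Y$ is a disjoint union of small affinoids, and embed each of them as a closed subspace of a unit polydisc. Since $s$ is smooth, over each piece the identity section has a neighbourhood $Y\times\mathbb B^m$. Here $(y,a)$ has source $y$, and $(y,0)$ is the identity. After rescaling $a$, we have
\begin{equation}\label{eq:coord}
t(y,a)=y+\tau(y,a),\qquad (t(y,a),b)\circ(y,a)=(y,\,a+b+\mu(y,a,b))
\end{equation}
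for restricted power series $\tau,\mu$ over $\O_K$ with $\tau(y,0)=0$ and $\mu(y,a,0)=\mu(y,0,b)=0$. For $\epsilon<1$ in $|K^\times|$, the arrows with $|a|\le\epsilon$ form an open subgroupoid $R_\epsilon\subseteq R$.

\subsection{Higgs fields}
\begin{Definition}
A \emph{Higgs field} on $y\in\Y(X)$ is an $\O$-linear map $\theta\colon T\to\Lie\Aut(y)$ whose values commute. The pairs $(y,\theta)$ form the groupoid $\Higgs_\Y(X)$ of \emph{Higgs objects}.
\end{Definition}
For $\Y=BG$ we have $\Lie\Aut(E)=\ad(E)$, so these are the $G$-Higgs bundles.

A \emph{lattice} $T^+\subseteq T$ is an open subgroup that is locally the $\O^+$-span of a basis. An \emph{action} of an $X$-group $\A$ on $V\in\Y(X_\vv)$ is a homomorphism $\A\to\Aut(V)$. A \emph{germ of action} is given \'etale-locally by an action of a lattice, up to shrinking the lattice.

\begin{Lemma}\label{l:germ}
For $y\in\Y(X)$, differentiation identifies germs of actions on $y$ with Higgs fields.
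\end{Lemma}
\begin{proof}
Locally, $\Aut(y)$ is a rigid group over an affinoid, with identity section $e$, and $\theta$ amounts to commuting invariant derivations $D_1,\dots,D_d$. These are bounded operators on an affinoid neighbourhood of $e$. Hence $f\mapsto e^*(\exp(\sum v_iD_i)f)$ converges for small $v$ and defines a morphism $\exp\theta\colon T^+\to\Aut(y)$. By Taylor expansion along the zero section, it is a homomorphism, and the only one with derivative $\theta$.
\end{proof}

\subsection{Constructible covers and twisting}
\begin{Definition}
A \emph{cover} of a vector group $L$ over $X$ is a commutative rigid $X$-group $\A$ with a separated, \'etale and surjective homomorphism $\A\to L$ whose kernel $F$ is $p$-power torsion. It is \emph{constructible} if $F$ is a filtered union of Zariski-constructible subgroups.
\end{Definition}
Locally on $X$, a cover contains every sufficiently small lattice as an open subgroup. So an action of a cover of $T$ has a germ. Over a closed polydisc in a geometric fibre of $L$, a cover is a disjoint union of finite \'etale spaces, by quasi-compactness. Hence any open and closed subspace of $\A$ that contains the zero section surjects onto $L$.

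\begin{Lemma}\label{l:interior}
Let $\A$ be a constructible cover, and let $Z\subseteq\A$ be a Zariski-closed subgroup that contains a neighbourhood of the zero section. Then the interior of $Z$ is a constructible cover.
\end{Lemma}
\begin{proof}
By the identity theorem, the interior is a union of connected components of $\A$. So it is open and closed, and surjects onto $L$. It is a subgroup because multiplication is smooth, hence open. Finally, an open and closed subspace of a Zariski-constructible \'etale space is Zariski-constructible.
\end{proof}

Suppose that a commutative group $\A$ acts on $V\in\Y(X_\vv)$, and let $P$ be an $\A$-torsor on $X_\vv$. Regluing $V$ by a cocycle for $P$ gives the \emph{twist} $P\otimes V\in\Y(X_\vv)$, which again has an $\A$-action. Twisting is compatible with pushout of torsors, and $P^{-1}\otimes-$ is its inverse.

\begin{Definition}
Let $\A$ be a lattice in $T$ or a cover of $T$. An $\A$-torsor on $X_\vv$ is \emph{tautological} if its class in $H^0(X,R^1\nu_*T)=H^0(X,T\otimes\wtOm)$ is the identity.
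\end{Definition}
A lift $\X$ gives a tautological $T$-torsor $\mathcal T_\X$, functorial in $(X,\X)$. This is the Higgs--Tate torsor of Abbes--Gros \cite{AGT}; see \cite[\S2]{H4} for rigid spaces.

There is also a local example. Let $U=\Spa(A)$ be \emph{toric}, that is, equipped with a map to the affinoid torus with coordinates $z_1,\dots,z_d$ that is a composite of rational localisations and finite \'etale maps. Adjoining $p^n$-th roots of the $z_i$ gives $U_n=\Spa(A_n)$. The limit $U_\infty=\Spa(A_\infty)$ is affinoid perfectoid, with Galois group $\Delta\cong\Z_p^d$. By \cite[Lemmas 4.5, 5.5]{Sch1}, we have topological isomorphisms
\begin{equation}\label{eq:toric}
A_\infty=\wh\bigoplus_{\alpha\in(\Z[1/p]\cap[0,1))^d}A\,z^\alpha,\qquad\Hom_{\mathrm{cts}}(\Delta,A)=\wtOm(U).
\end{equation}
The identity of $T$ thus corresponds to a homomorphism $j\colon\Delta\to T(U)$, whose image spans a lattice $T^+$. The pushout $Q_U$ of $U_\infty$ along $j$ is a tautological $T^+$-torsor. Passing to $U_n$ replaces $\Delta$ by $\Delta_n=p^n\Delta$ and $T^+$ by $p^nT^+$.

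\begin{Lemma}\label{l:taut}
Every tautological $\A$-torsor is \'etale-locally induced from $Q_U$, for a lattice as small as we like.
\end{Lemma}
\begin{proof}
It suffices to see that $R^1\nu_*\A\to R^1\nu_*T$ is injective. For lattices this is \cite[Theorem 1.2]{H3} for the group $(\G_a^+)^d$. For covers it follows from $R^1\nu_*F=0$.
\end{proof}

\section{The local correspondence}\label{s:local}
\begin{Theorem}\label{t:local}
Let $\Y$ be any rigid stack.
\begin{enumerate}
\item Every $V\in\Y(X_\vv)$ is \'etale-locally of the form $Q_U\otimes y$, for a toric $U$ and some $y\in Y(U)$ with an action of $T^+$.
\item Every morphism $Q_U\otimes y\to Q_U\otimes y'$ commutes with the germs of the actions.
\end{enumerate}
\end{Theorem}
The first step extends Heuer's reduction of structure group \cite{H2} to groupoids. The other steps are versions of the approximation arguments of Tate, Sen and Faltings. We write $|\cdot|$ for supremum norms.

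\begin{Lemma}\label{l:reduction}
Let $\epsilon=|p|$. \'Etale-locally on $X$, the object $V$ comes from $[Y/R_\epsilon]$.
\end{Lemma}
\begin{proof}
We may assume that $X$ is affinoid. Consider the v-sheaves $Z=X\times_\Y Y$ and $\bar Z=Z/R_\epsilon$ over $X$. We need \'etale-local sections of $\bar Z$. We claim that
\begin{equation}\label{eq:limit}
\bar Z(\varprojlim S_i)=\varinjlim\bar Z(S_i)
\end{equation}
for cofiltered systems of spatial diamonds over $X$. Filtered colimits commute with equalisers, so by v-descent we may assume that $V$ lifts to $Y$ over the $S_i$.

For $S$ equal to some $S_i$ or to their limit, $Z_S\to S$ is then a base change of $s$. Thus $Z_S$ is locally spatial and quasi-separated, and $Z_S\to S$ is open. Let $\delta\colon Z_S\times_SZ_S\to R$ send two points to the arrow between them. The preimage in $Z_S$ of a section of $\bar Z$ is open and surjects onto $S$. So sections of $\bar Z$ over $S$ are represented by the quasi-compact opens $W\subseteq Z_S$ that surject onto $S$ and satisfy $\delta(W\times_SW)\subseteq R_\epsilon$. Two such opens give the same section if and only if $\delta(W\times_SW')\subseteq R_\epsilon$. Quasi-compact opens, and each of these conditions, descend to a finite level in a limit of spectral spaces. This proves \eqref{eq:limit}.

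By \cite[Proposition 11.24]{Sch2}, some cofiltered limit $X'$ of \'etale covers of $X$ is strictly totally disconnected. The sheaf $\bar Z$ has a section over an affinoid perfectoid v-cover $S\to X'$. Write $S$ as a limit of rational opens $S_j$ in perfectoid polydiscs over $X'$. Each $S_j\to X'$ is surjective, hence has a section \cite[Lemma 9.5 and proof of Proposition 14.7]{Sch2}. By \eqref{eq:limit}, $\bar Z$ has a section over some $S_j$, hence over $X'$, hence over an \'etale cover of $X$.
\end{proof}

We may now work on a connected toric $U$, and with a single affinoid piece $Y$ of the atlas.

\begin{Lemma}\label{l:perfectoid}
Suppose that $V$ comes from $[Y/R_\epsilon]$ on $U$. Then it is given by a point $y\in Y(U_\infty)$ and a continuous cocycle of arrows $(y,c_\gamma)\colon y\to\gamma y$, where $\gamma\in\Delta$ and $c_\gamma\in A_\infty^m$, $|c_\gamma|<1$.
\end{Lemma}
\begin{proof}
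On an affinoid perfectoid v-cover $S\to U_\infty$, the object $V$ is given by $y\in Y(S)$ with a descent datum to $U$ in $R_\epsilon$. Let $c\in\O(S\times_{U_\infty}S)^m$ be the coordinates of its restriction. By \eqref{eq:coord}, the \v Cech differential satisfies $|\delta c|\le|c|^2$.

Fix $\lambda>1$ with $\lambda^2\epsilon<1$. Almost acyclicity of $\O^+$ in degrees $2$ and $1$ gives $b\in\O(S)^m$ with $|b|\le\lambda|c|$ and $|c+\delta b|\le\lambda|c|^2$. Transport $y$ and the descent datum along the arrow $(y,b)$. By \eqref{eq:coord}, the new cocycle differs from $c+\delta b$ by at most $\lambda^2|c|^2$. So its norm is at most $\lambda^2|c|^2$.

We iterate. The composites of the arrows converge, and in the limit $c=0$. Then $y$ descends to $U_\infty$, and the descent datum descends to $U_\infty\times_UU_\infty=\Delta\times U_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}(1)]
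Let $\gamma_1,\dots,\gamma_d$ be a basis of $\Delta_n$, and let $\partial$ be the differential of the Koszul complex of the $\gamma_i-1$ on $A_\infty$. Let $q$ be the projection onto the summands of \eqref{eq:toric} on which $\Delta_n$ acts by a non-trivial character $\chi$. Its kernel is $A_n$.

On each such summand, choose $i$ with $\chi(\gamma_i)\ne1$, and let $h$ be $(\chi(\gamma_i)-1)^{-1}$ times contraction with the $i$-th basis vector. Put $h=0$ on $A_n$. Then
\[h\partial+\partial h=q,\qquad h^2=0,\qquad h\partial h=h.\]
Since $|\chi(\gamma_i)-1|\ge|p|$, the norms of $q$ and $h$ are bounded by a constant $\kappa\ge1$ that does not depend on $n$. Fix $0<\eta<\min(\kappa^{-2},|p|^2)$. Choose $n$ so large that $c=(c_i)_i=(c_{\gamma_i})_i$ satisfies $|c|\le\eta/\kappa$.

\emph{We first arrange that $hc=0$.} Suppose that $|c|,|hc|\le\eta$, and transport along the arrow $(y,b)$ with $b=-hc$. The new cocycle $c'$ has norm at most $\eta$ and satisfies
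\[b+c_i'+\mu(y,b,c_i')=c_i+\gamma_ib+\mu(y,c_i,\gamma_ib).\]
Thus $|c'-c-\partial b|\le\eta|b|$. As $h(c+\partial b)=0$, we get $|hc'|\le\kappa\eta|hc|$. Iterating, we reach $hc=0$ and $|c|\le\eta$.

\emph{We claim that $y$ and $c$ are now defined over $A_n$.} By \eqref{eq:coord} and commutativity of $\Delta$,
\[(\partial y)_i=\tau(y,c_i),\qquad(\partial c)_{ij}=\mu(y,c_j,\gamma_jc_i)-\mu(y,c_i,\gamma_ic_j).\]
Put $u=|qy|=|h\partial y|$ and $w=|qc|=|h\partial c|$. Both are at most $\kappa\eta<1$. So we can evaluate $\tau$ and $\mu$ at $\bar y=y-qy$ and $\bar c=c-qc$. The values lie in $A_n$ and are killed by $h$. Moreover,
\[|\tau(y,c_i)-\tau(\bar y,\bar c_i)|\le\max(\eta u,w),\qquad
|\mu(y,c_i,\gamma_ic_j)-\mu(\bar y,\bar c_i,\bar c_j)|\le\max(\eta^2u,\kappa\eta w).\]
The first bound gives $u\le\kappa\max(\eta u,w)$, so $u\le\kappa w$. The second then gives $w\le\kappa^2\eta w$. Hence $w=u=0$.

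The $g_i=(y,c_i)$ are therefore commuting automorphisms of $y\in Y(U_n)$. Composition with $g_i$ is the map $a\mapsto c_i+a+\mu(y,c_i,a)$. It acts on $A_n\langle a\rangle$ by an operator $g_i^*$ with $\|g_i^*-1\|\le\eta<|p|^2$. So the series $\sum_k\binom zk(g_i^*-1)^k$ converges for $|z|\le1$, and it interpolates the powers of $g_i$ by a morphism from the unit disc over $U_n$. The non-negative integers are Zariski-dense in the disc. Hence these morphisms are commuting homomorphisms to $\Aut(y)$. They define an action of $p^nT^+$ on $y$, and $V=Q_{U_n}\otimes y$ for this action or its inverse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}(2)]
The lattice $T^+$ acts on $J=\Isom(y,y')$ by conjugation, and hence so does $\Delta$. A morphism as in (2) is a $\Delta$-equivariant $U$-morphism $g\colon U_\infty\to J$.

Fix a point of $U_\infty$ and an affinoid open $W\subseteq J$ containing its image. For large $n$, the lattice $p^nT^+$ preserves $W$, and every $\gamma\in\Delta_n$ acts on the Banach algebra $\O(W)$ with $\|\gamma-1\|<|p|$. After enlarging $n$, our point has a neighbourhood in $g^{-1}(W)$ that is the preimage $U'_\infty$ of a rational open $U'\subseteq U_n$.

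Decompose $g^*\colon\O(W)\to\O(U'_\infty)$ by \eqref{eq:toric} for $U'$. The component $\varphi$ for a character $\chi$ of $\Delta_n$ is bounded and satisfies $\varphi\circ(\gamma-1)=(\chi(\gamma)-1)\varphi$. If $\chi(\gamma)\neq1$, then $|\chi(\gamma)-1|\ge|p|$, which forces $\varphi=0$. So $g$ comes from a section of $J$ over $U'$, and this section is fixed by $\Delta_n$. By Zariski density it is fixed by $p^nT^+$.
\end{proof}

By Theorem~\ref{t:local} and Lemma~\ref{l:taut}, the germs of actions on $V$ given by its local presentations $Q_U\otimes y$ agree. They glue to the \emph{canonical Higgs field} of $V$, which commutes with all morphisms.

Let $\A$ be a lattice in $T$ or a cover of $T$. Write $\Y^\A(X)$ for the groupoid of objects of $\Y(X)$ with an $\A$-action. Write $\Y^\A(X_\vv)$ for the groupoid of objects of $\Y(X_\vv)$ with an $\A$-action whose germ is the canonical Higgs field. In both cases morphisms are equivariant.

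\begin{Proposition}\label{p:twist}
Twisting by a tautological $\A$-torsor $P$ is an equivalence $\Y^\A(X)\isom\Y^\A(X_\vv)$.
\end{Proposition}
\begin{proof}
Locally $P$ is induced from $Q_U$, so the germ on $P\otimes y$ is the canonical one. Conversely, let $V\in\Y^\A(X_\vv)$. Locally $V=Q_U\otimes y$, equivariantly for a small lattice $T^+\subseteq\A$. Then $P^{-1}\otimes V\cong y$ locally, so $P^{-1}\otimes V$ lies in $\Y(X)$.
\end{proof}

\begin{Remark}
For a lattice, equivariance can be checked on germs by the identity theorem. So a reduction of $\mathcal T_\X$ to a lattice $T^+$ gives an equivalence between the full subcategories of objects whose Higgs field converges on $T^+$. This is a small correspondence for every rigid stack and without properness. For rigid groups, such a result is anticipated in \cite[\S1.4]{HWZ}.
\end{Remark}

\section{The exponential for torsors}\label{s:exp}
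\subsection{Covers of affine space}
We need the exponential of \cite[Theorem 6.12]{HWZ}, which rests on \cite{Far}, for kernels that need not have finite corank. We therefore give a direct argument.

Let $M$ be an abelian $p$-power torsion group. Let $H$ be an $M$-torsor on the affine space $\G_a^m$, with a marked point over $0$. For a closed polydisc $B$ around $0$, let $H_B$ be the component of $H|_B$ through the marked point. Its stabiliser $M_B\subseteq M$ is finite.

\begin{Lemma}\label{l:affine}
Let $\chi\colon M\to\mu_{p^\infty}(K)$ be a character.
\begin{enumerate}
\item There is a unique $\chi$-equivariant morphism $w_\chi\colon H\to\wh\G_m$ that sends the marked point to $1$. Its logarithm is an entire function $\lambda_\chi$ on $\G_a^m$.
\item If $H$ is a cover of $\G_a^m$, marked by its identity, then $\lambda_\chi$ is linear.
\item If $\lambda_\chi$ is linear, then $\chi(M_B)=1$ if and only if $|\lambda_\chi|<|p|^{1/(p-1)}$ on $B$. In that case $w_\chi=\exp(\lambda_\chi)$ on $H_B$.
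\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Uniqueness holds because units on $\G_a^m$ are constant. The polydisc $B_r$ of radius $r$ has trivial Picard group. So on $B_r$, the pushout of $H$ along $\chi$ is given by a $p$-power root $w_r$ of a unit, with $w_r=1$ at the marked point. For $r'>r$, the quotient $w_{r'}/w_r$ is a unit on $B_r$ with value $1$ at $0$. It is therefore within $\rho/r$ of $1$ on $B_\rho$. Hence the $w_r$ converge.

(2) The function $w_\chi(h+h')/(w_\chi(h)w_\chi(h'))$ descends to a unit on $\G_a^{2m}$, so it equals $1$.

(3) If $\chi(M_B)=1$, then $w_\chi|_{H_B}$ descends to a function on $B$ with Taylor series $\exp(\lambda_\chi)$. This gives the bound. Conversely, the bound gives $w_\chi=\exp(\lambda_\chi)$ on $H_B$ by the identity theorem, so $\chi(M_B)=1$.
\end{proof}

\begin{Lemma}\label{l:exp}
Let $H$ be a cover of $\G_a$ over $K$ with kernel $M$. There is a unique point $e_H\in H(K)$ over $1$ with $w_\chi(e_H)=\Exp(\lambda_\chi(1))$ for all $\chi$. It is functorial in $H$.
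\end{Lemma}
\begin{proof}
Let $B$ have radius $|p|^{-2}$, and choose $h\in H_B(K)$ over $1$. The map $\chi\mapsto\Exp(\lambda_\chi(1))/w_\chi(h)$ is a homomorphism to $\mu_{p^\infty}(K)$. By Lemma~\ref{l:affine}(3), it is trivial on the characters that kill $M_B$. So it is evaluation at some $m\in M_B$, and we take $e_H=h+m$. Characters separate the points of $M$, which gives uniqueness and functoriality.
\end{proof}

\subsection{Lifting torsors}
From now on, $X$ is smooth and proper.

\begin{Proposition}\label{p:lift}
Let $\A\to L$ be a constructible cover, and let $\mathcal T$ be an $L$-torsor on $X_\vv$. Then $\Exp$ determines a lift $\Exp_\A(\mathcal T)$ of $\mathcal T$ to an $\A$-torsor. It is functorial in $(\A\to L,\mathcal T)$ and compatible with pullback in $X$.
\end{Proposition}
\begin{proof}
We may assume that $X$ is connected. Choose a non-empty finite family $\Sigma$ of points $\sigma\in\mathcal T(K)$, with images $x_\sigma\in X(K)$. For a smooth rigid space $S$, let $H_\Sigma(S)$ be the set of isomorphism classes of the following data:
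\begin{itemize}
\item a function $t\in\O(S)$;
\item an $\A$-torsor $P$ on $(X\times S)_\vv$ lifting the pushout $t\mathcal T$ of $\mathcal T$ along $t\colon L\to L$;
\item for each $\sigma\in\Sigma$, a section of $P$ over $x_\sigma\times S$ lifting $t\sigma$.
\end{itemize}
An automorphism of such data is a section of $F=\ker(\A\to L)$ that vanishes on $x_\sigma\times S$. It is zero, because $F$ is separated and \'etale. So $H_\Sigma$ is an \'etale sheaf, and the Baer sum makes $t\colon H_\Sigma\to\G_a$ a homomorphism.

Let $\pi\colon X\times S\to S$ be the projection. By proper base change and passage to filtered colimits, the sheaves $R^i\pi_*F$ are constant and $p$-power torsion. The kernel $M$ of $t$ sits in an exact sequence
\[\pi_*F\to\textstyle\bigoplus_\sigma F_{x_\sigma}\to M\to R^1\pi_*F\to0.\]
By the five lemma, $M$ is the constant sheaf on the $p$-power torsion group $M(K)$.

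Now let $S=\G_a$ with coordinate $t$. The obstruction to lifting $t\mathcal T$ locally on $S$ is a section of the constant sheaf $R^2\pi_*F$. It vanishes at $t=0$, hence everywhere. The sections over $x_\sigma\times S$ exist \'etale-locally. Thus $H_\Sigma$ is a cover of $\G_a$.

The point $e_{H_\Sigma}$ of Lemma~\ref{l:exp} is a rigidified lift $P_\Sigma$ of $\mathcal T$, unique up to unique isomorphism. For $\Sigma\subseteq\Sigma'$, functoriality for $H_{\Sigma'}\to H_\Sigma$ gives a unique isomorphism $P_{\Sigma'}\cong P_\Sigma$ that respects the sections indexed by $\Sigma$. We define $\Exp_\A(\mathcal T)$ as the limit of this system of isomorphisms. Pushout and pullback also induce homomorphisms between the covers $H_\Sigma$. This gives the functoriality, and uniqueness gives compatibility with composition.
\end{proof}

\subsection{The correspondence for exponentiable objects}
\begin{Definition}
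A Higgs object is \emph{exponentiable} if its Higgs field is the germ of an action of a constructible cover of $T$. An object of $\Y(X_\vv)$ is exponentiable if this holds for its canonical Higgs field.
\end{Definition}

\begin{Theorem}\label{t:general}
For every rigid stack $\Y$, the choices $\X$ and $\Exp$ determine an equivalence between the full subcategories of exponentiable objects in $\Y(X_\vv)$ and in $\Higgs_\Y(X)$. It is natural in $\Y$ and $(X,\X)$.
\end{Theorem}
\begin{proof}
The constructible covers of $T$ form a cofiltered category. Indeed, they admit fibre products over $T$, and Lemma~\ref{l:interior} applies to the equaliser of two morphisms.

Let $f$ be a morphism between two objects with $\A$-actions, and suppose that $f$ commutes with the germs. If the objects lie in $\Y(X)$, the subgroup of $\A$ commuting with $f$ is Zariski-closed, since $\Isom$ is separated. The same holds for objects of $\Y^\A(X_\vv)$, as we see by twisting locally with $Q_U^{-1}$. By Lemma~\ref{l:interior}, $f$ is equivariant for a smaller constructible cover. So the two categories in the theorem are
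\[\varinjlim_\A\Y^\A(X_\vv)\qquad\text{and}\qquad\varinjlim_\A\Y^\A(X).\]
The torsors $\Exp_\A(\mathcal T_\X)$ are tautological and functorial in $\A$. Proposition~\ref{p:twist} now gives the equivalence.

Twisting commutes with morphisms of stacks, which gives naturality in $\Y$. Let $f\colon X'\to X$ be a morphism with a lift $\X'\to\X$. Then $T_{X'}\times_{f^*T}f^*\A$ is a constructible cover of $T_{X'}$. Naturality in $f$ follows by applying Proposition~\ref{p:lift} to $\mathcal T_{\X'}\to f^*\mathcal T_\X$.
\end{proof}

For Theorem~\ref{t:main}, it remains to show that all objects are exponentiable. The next lemma lets us treat both sides at once.

\begin{Lemma}\label{l:glue}
Suppose that each Higgs object $(y,\theta)$ is \'etale-locally assigned a subgroup $\B(y,\theta)\subseteq T\times\Aut(y)$, compatibly with isomorphisms and localisation. Assume that it is separated, \'etale and surjective over $T$, and that it contains the graph of $\exp\theta$ on a small lattice as a central subgroup.

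Then for every object of $\Higgs_\Y(X)$ or $\Y(X_\vv)$, these groups glue to a rigid $X$-group $\B\to T$. It acts on the object, and the germ of this action is the (canonical) Higgs field.
\end{Lemma}
\begin{proof}
For Higgs objects this is descent. Let $V=Q_U\otimes y$. Sections of $Q_U$ identify $\Aut(V)$ with $\Aut(y)$ v-locally. The ambiguity is conjugation by $\exp\theta(T^+)$, which fixes $\B(y,\theta)$ pointwise. So $\B(y,\theta)$ embeds in $T\times\Aut(V)$. By Theorem~\ref{t:local}(2) and Lemma~\ref{l:taut}, two presentations of $V$ differ locally by an isomorphism of Higgs objects. Hence the images agree and glue.
\end{proof}

\section{The case of algebraic stacks}\label{s:alg}
Let $\Y$ be as in Theorem~\ref{t:main}(a), and let $(y,\theta)$ be a Higgs object on a connected smooth affinoid $U=\Spa(A)$. In the following construction, $T$ may be any vector group. After localising, $\exp\theta$ is defined on a lattice $T^+$, and $\Aut(y)=I^\an$ for a separated group algebraic space $I$ of finite type over $A$.

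A morphism from an affinoid $\Spa(A')$ to such an analytification lifts \'etale-locally to an affine chart. So it is \'etale-locally given by an $A'$-point. This applies in particular to isomorphisms between objects of $\Y(U)$.

Let $L$ be the fraction field of $A$. Let $H\subseteq I_L$ be the Zariski closure of the image of the formal exponential of $\theta$. This is a connected commutative algebraic group, the smallest one whose Lie algebra contains $\theta(T)$. Its formation commutes with extension of $L$. Let $\bar H\subseteq I$ be its schematic closure. For every flat $A$-algebra $A'$,
\[\bar H(A')=I(A')\cap H(A'\otimes_AL)\]
is a commutative group. In particular, $\exp\theta$ factors through $\bar H^\an$ on all infinitesimal neighbourhoods of the zero section, hence on $T^+$. Define an abelian sheaf on smooth rigid spaces over $U$ by
\[\A(y,\theta)(S)=\{(v,g)\in T(S)\times\bar H^\an(S)\ :\ g^{p^n}=\exp\theta(p^nv)\text{ for $n\gg0$, locally on $S$}\}.\]

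\begin{Lemma}\label{l:kernel}
The kernel of $\A(y,\theta)\to T$ is represented by a separated \'etale group $F$ over $U$, and each $F[p^n]$ is Zariski-constructible.
\end{Lemma}
\begin{proof}
Let $J\subseteq I$ be the closure of the finite $L$-group $H[p^n]$, and let $W\subseteq J$ be the locus where $J$ is \'etale over $A$. For flat $A'$ we have $J(A')=\bar H(A')[p^n]$.

The identity section is open in the subspace $\{g^{p^n}=1\}$ of $I$, because its conormal module is killed by $p^n$. So it is open in $J$. Now $J_{A'}$ is the closure of its generic fibre, and is therefore stable under translation by any $g\in J(A')$. Thus $g$ is an open immersion into $J_{A'}$. By flat descent, $g$ factors through $W$.

Hence $W^\an$ represents the $p^n$-torsion of the kernel. As $W$ is separated, \'etale and of finite type over $A$, it is finite \'etale along a stratification of $\Spec A$.
\end{proof}

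\begin{Lemma}\label{l:surj}
The homomorphism $\A(y,\theta)\to T$ is surjective for the \'etale topology.
\end{Lemma}
\begin{proof}
Let $v$ be a $(C,C^+)$-point of $T$, and choose $n$ with $p^nv\in T^+$. Let $J_n\subseteq p^{-n}T^+\times_U\bar H^\an$ be the closed subspace defined by $g^{p^n}=\exp\theta(p^nv)$. It suffices to find a point over $v$ at which $J_n\to T$ is \'etale. Since $\bar H$ is algebraic and the \'etale locus is Zariski-open, $C^+$ plays no role. After base change to $C$, the point $v$ is classical.

Let $A_k=\O_{T,v}/\mathfrak m_v^k$, with its tautological point $v_k\in T(A_k)$. The Weil restriction $I_k$ of $I_{A_k}$ to $C$ is an algebraic group, and the kernel of $I_k\to I_1$ is unipotent. Consider the homomorphism $t\mapsto\exp\theta(tp^nv_k)$ from the unit disc to $I_k^\an$. Let $H_k$ be the Zariski closure of its image. This group is connected and commutative, and $H_k(C)\subseteq\bar H(A_k)$.

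As $H_1(C)$ is divisible, it contains an element $g$ with $g^{p^n}=\exp\theta(p^nv)$. The map $H_k(C)\to H_1(C)$ is surjective with uniquely divisible kernel. So $g$ has a unique lift $g_k\in H_k(C)$ with $g_k^{p^n}=\exp\theta(p^nv_k)$. These lifts form a formal section of $J_n\to T$ through $(v,g)$.

It remains to see that $J_n\to T$ is unramified at $(v,g)$. The map of complete local rings is then surjective and split injective, hence an isomorphism. Up to translation, the derivative at $g$ of the $p^n$-th power map of $I_1$ is
\[1+\Ad(g)+\dots+\Ad(g)^{p^n-1}.\]
The eigenvalues of $\Ad(g)$ have the form $\chi(g)$ for algebraic characters $\chi$ of $H_1$. Write $\chi(\exp\theta(tp^nv))=\exp(ct)$. If $\chi(g)$ is a root of unity, then $c=0$, so $\chi=1$ by density. Hence the derivative is invertible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(a)]
By Lemmas~\ref{l:kernel} and \ref{l:surj}, $\A(y,\theta)$ is an $F$-torsor over $T$. By descent it is represented by a constructible cover. The construction commutes with isomorphisms. It also commutes with \'etale localisation, because schematic closure commutes with flat base change.

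Lemma~\ref{l:glue} therefore gives a cover acting on any object of $\Higgs_\Y(X)$ or $\Y(X_\vv)$. This cover is constructible, since the $p^n$-torsion of its kernel is \'etale-locally Zariski-constructible. Now apply Theorem~\ref{t:general}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}(1)]
Apply naturality to $B\mathcal G\to S$. Both sides of the correspondence for $S$ are the set of morphisms $X\to S^\an$. Take the fibres over the given morphism.
\end{proof}

\section{The case of rigid groups}\label{s:groups}
We obtain a cover for $G$ from the one for its adjoint representation. The main issue is that $\pi_0(G)$ could act on the torsion of $G^\circ$ with infinite orbits, which would destroy constructibility. Lemma~\ref{l:orbits} rules this out for the torsion that we need.

Until \S\ref{s:end}, $G$ is connected and locally $p$-divisible. Both properties persist under extension of the base field. Recall that the centre $Z(G)$ is the kernel of $\Ad$ \cite[\S2.2]{HWZ}. Let $\mathbf G\subseteq\GL(\g)$ be the Zariski closure of $\Ad(G)$, and let $\mathbf D$ be its derived group. Then $\Lie\mathbf D=\ad[\g,\g]$ by \cite[7.8, 7.9]{Bor}.

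\subsection{One-parameter groups and torsion}
\begin{Lemma}\label{l:oneparam}
For $x\in\g(K)$, the graph of $t\mapsto\exp(tx)$ extends to a subgroup $H_x\subseteq\G_a\times G$ that is a connected cover of $\G_a$. Every connected cover of $\G_a$ with a homomorphism to $G$ of derivative $x$ maps onto $H_x$.
\end{Lemma}
\begin{proof}
Let $Z_x\subseteq G$ be the centraliser of $x$, and let $Z'\subseteq Z_x$ be the subgroup acting trivially on $\Lie Z_x$. Then $Z'^\circ$ is central in $Z'$, and $x\in\Lie Z'$. The group
\[H=\{(t,g)\in\G_a\times\wh{Z'^\circ}:\log g=tx\}\]
is \'etale over $\G_a$ with $p$-power torsion kernel \cite[\S6.1]{HWZ}. We show that it surjects onto $\G_a$.

Fix $r\in|K^\times|$. By hypothesis, there is a connected \'etale $t\colon S\to\G_a\setminus\{0\}$ whose image contains the Gauss point of radius $r$, and a map $g\colon S\to\wh G$ with $\log g=tx$ along which $\log$ is \'etale. For $s\in S(K)$, the element $g(s)$ lies in $Z_x$. It is isolated in its fibre of $\log$, and conjugation by $Z_x$ preserves this fibre. Hence $g(s)\in Z'$.

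Fix $s_0\in S(K)$. Then $(t-t(s_0),\,g\cdot g(s_0)^{-1})$ is a morphism $S\to H$. So the image of $H$ contains a translate of a neighbourhood of the Gauss point. Taking differences, it contains the disc of radius $r$.

Thus $H$ is a cover, and we let $H_x$ be its identity component. Any other connected cover as in the statement maps to $H_x$ by the identity theorem. Its image is an open subgroup that surjects onto $\G_a$. The complement is a union of translates by $K$-points, so it is open, hence empty.
\end{proof}

\begin{Lemma}\label{l:torsion}
\begin{enumerate}
\item The \'etale sheaf $\Ad(G)$ contains $\mathbf D$. So $\mathbf D$ acts on $G$ by conjugation.
\item Every connected component of $G[p^n]=\{g:g^{p^n}=1\}$ is a $\mathbf D$-orbit, and is finite \'etale over $\mathbf G[p^n]$.
\item Let $x\in\g(C)$, and form $H_x$ for $G_C$. If $(t,g)\in H_x(C)$, then $g$ extends to a $(C,C^+)$-point of $G$ for every $C^+$.
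\end{enumerate}
\end{Lemma}
\begin{proof}
(1) The group $\mathbf D$ is a semidirect product of a semisimple and a unipotent group. So its Lie algebra has a basis of nilpotent elements $\ad x_i$. The map $(t_i)\mapsto\prod\exp(t_i\ad x_i)$ to $\mathbf D$ is generically \'etale, and it lifts to $\prod H_{x_i}\to G$. Hence the group $\Ad(G)$ contains a dense Zariski-open of $\mathbf D$, and thus all of $\mathbf D$.

(2) Let $g\in G[p^n](K)$ and $b=\Ad(g)$. The operator $b$ is semisimple and acts trivially on $\g/[\g,\g]$. So the tangent space of $G[p^n]$ at $g$ is
\[\ker(1+b+\dots+b^{p^n-1})=(1-b)\g=(1-b)[\g,\g].\]
The orbit map $\mathbf D\to G[p^n]$ is therefore surjective on tangent spaces. As its source is smooth, it is a smooth map. In the same way, the $\mathbf D$-orbits in $\mathbf G[p^n]$ are open, hence also closed.

If $(1-b)x$ is central for some $x\in\g$, then $(1-b)^2x=0$, so $(1-b)x=0$. The stabilisers $\mathbf D_g\subseteq\mathbf D_b$ thus have the same Lie algebra, and $\mathbf D_g$ has finite index in the algebraic group $\mathbf D_b$. So $\mathbf D/\mathbf D_g$ is open in $G[p^n]$ and finite \'etale over $\mathbf G[p^n]$. The second property shows that it is also closed.

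(3) Choose $g'\in\wh G(C,C^+)$ with $\log g'=tx$, taking $g'=1$ if $t=0$. It centralises $x$, hence $H_x$. So $g'^{-1}g$ is $p$-power torsion. By (2) it lies on an algebraic variety, so it extends to $(C,C^+)$.
\end{proof}

\subsection{The local construction}
Let $\theta\colon T\to\g\otimes\O$ be a Higgs field on the trivial $G$-bundle over a connected smooth affinoid $U$. As in \S\ref{s:alg}, $T$ may be any vector group. Let $\A^{\ad}\subseteq T\times\GL(\g)$ be the constructible cover attached there to $\ad\theta$, and let $F^{\ad}$ be its kernel. By minimality of the group $H$ in \S\ref{s:alg}, each point $(v,b)$ of $\A^{\ad}$ has $b\in\mathbf G$, and $b$ fixes $\theta(T)$. Put
\[\B(\theta)=\{(v,g)\in T\times\wh G:\ \log g=\theta(v),\ (v,\Ad g)\in\A^{\ad}\}.\]

\begin{Lemma}\label{l:B}
The space $\B(\theta)$ is a group, and it is separated, \'etale and surjective over $T$. It contains the graph of $\exp\theta$ centrally, and its commutators lie in $Z(G)$. For $v\in T(C)$, the map $(t,g)\mapsto(tv,g)$ sends $H_{\theta(v)}$ into $\B(\theta)$.
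\end{Lemma}
\begin{proof}
Let $(v,g)$ and $(v',g')$ be points of $\B(\theta)$. Both $g$ and $g'$ fix $\theta(T)$, so they commute with $\exp\theta(T^+)$. Their commutator $c$ lies in $Z(G)$, because $\A^{\ad}$ is commutative. For large $n$ we get $c^{p^n}=[g,g'^{p^n}]=1$, and then $(gg')^{p^{n+1}}=g^{p^{n+1}}g'^{p^{n+1}}$. So $\B(\theta)$ is a group.

We check that $\B(\theta)\to\A^{\ad}$ is \'etale at a $K$-point $(v_0,g_0)$. Let $(v,b)$ be a deformation of $(v_0,\Ad g_0)$ over a local Artin $K$-algebra. The element $b\Ad(g_0)^{-1}$ is infinitesimal. Taking $p^n$-th powers in the commutative group $\mathbf G/\mathbf D$, we see that its logarithm is congruent to $\ad\theta(v)-\ad\theta(v_0)$ modulo $\Lie\mathbf D$. So this logarithm lies in $\ad\g$, and $b=\Ad(g_1)$ for a deformation $g_1$ of $g_0$. Now $z=g_1^{p^n}\exp\theta(-p^nv)$ is infinitesimal and central. It follows that $g_1z^{-1/p^n}$ is the unique lift of $(v,b)$.

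Let $v\in T(C,C^+)$. Form the fibre product over $\G_a$ of $H_{\theta(v)}$ with the pullback of $\A^{\ad}$ along $t\mapsto tv$. Its identity component surjects onto $H_{\theta(v)}$, and on it $\Ad g=b$ by the identity theorem. This proves the last assertion, and gives a $C$-point of $\B(\theta)$ over $v$. Its image in $G$ extends to $(C,C^+)$ by Lemma~\ref{l:torsion}(3). Its image in $\A^{\ad}$ extends because the stalks of $F^{\ad}$ do not depend on $C^+$.
\end{proof}

\begin{Lemma}\label{l:orbits}
Let $x\in\g(K)$ and $(0,g)\in H_x(K)$, say with $g^{p^n}=1$. Then the connected component of $g$ in $G[p^n]$ has finite orbit under $\Aut(G)$.
\end{Lemma}
\begin{proof}
\emph{Reduction to regular $x$.} Apply Lemma~\ref{l:B} to a small polydisc $U\subseteq\g$ around $x$, with $T=\G_a\times U$ and $\theta(t,x')=tx'$. The identity component of the fibre of $\B(\theta)$ at $x'\in U(K)$ is $H_{x'}$. Choose a disc $B$ such that $(0,g)$ lies in the finite \'etale cover $D=(H_x)_B$ of $B$.

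Since $\B(\theta)\to T$ is \'etale, after shrinking $U$ the inclusion of $D$ extends to a morphism $D\times U\to\B(\theta)$ over $T$. It maps $D\times\{x'\}$ into $H_{x'}$, and it maps $\{(0,g)\}\times U$ into one component of $G[p^n]$. Regular elements are dense in $\g$. So we may assume that $x$ lies in a Cartan subalgebra $\h$.

All Cartan subalgebras are conjugate under $\mathbf D(K)$ \cite[VII, \S3]{Bou}, and $\mathbf D$ preserves the components of $G[p^n]$. It therefore suffices to consider the group $\Gamma$ of automorphisms of $G$ that preserve $\h$.

\emph{A torsor on $\h$.} Let $N$ be the identity component of the normaliser of $\h$. Its Lie algebra is $\h$, and it acts on $\h$ through the unipotent group $\exp(\ad\h)$. Hence any $g'\in\wh N$ acts by $\exp(\ad\log g')$. It follows that $\log\colon\wh N\to\h$ is \'etale, and that two points of a fibre differ by an element of $M=Z(N)[p^\infty]$. This map is surjective by Lemma~\ref{l:torsion}(3), because $H_{x'}$ maps to $N$ for $x'\in\h(C)$. So $\wh N$ is an $M$-torsor on $\h$.

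Its pullback along $t\mapsto tx'$ is a cover of $\G_a$ with identity component $H_{x'}$. By Lemma~\ref{l:affine}, the entire functions $\lambda_\chi$ on $\h$ are linear on every line through $0$. So they are linear. They are uniformly bounded near $0$, where the torsor is trivial, and $\Gamma$ permutes them. Therefore
\[\|x'\|=\sup_\chi|\lambda_\chi(x')|\]
is a $\Gamma$-invariant seminorm on $\h(K)$.

\emph{Finiteness.} Let $M_{x'}\subseteq M$ be the stabiliser of the identity component of $H_{x'}$ over the unit disc. Fix $\rho>0$. Choose a polydisc $B\subseteq\h$ that contains $\{\|x'\|\le\rho\}$ modulo the kernel of the seminorm. By Lemma~\ref{l:affine}(3), a character that kills $M_B$ also kills $M_{x'}$ whenever $\|x'\|\le\rho$. So the $\Gamma$-stable set $\bigcup_{\|x'\|\le\rho}M_{x'}$ lies in the finite group $M_B$. Since $g\in M_{cx}$ for $|c|$ large, its $\Gamma$-orbit is finite.
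\end{proof}

\subsection{The case of general $G$}\label{s:end}
\begin{proof}[Proof of Theorem~\ref{t:main}(b) and Corollary~\ref{c:main}(2)]
Let $G$ be any locally $p$-divisible group, and first let $\Y=BG$. The groups $\B(\theta)$ formed with $G^\circ$ are compatible with conjugation by sections of $G$. By Lemma~\ref{l:glue}, any $G$-Higgs bundle or $G$-torsor on $X_\vv$ carries an action of a group $\B\to T$ that is locally $\B(\theta)$. We construct a constructible cover inside $\B$ in three steps.

\emph{Step 1: the kernel.} The kernel $F$ of $\B\to T$ is locally $F^{\ad}\times_{\mathbf G}G^\circ[p^\infty]$. By Lemma~\ref{l:torsion}(2), it is locally a disjoint union of Zariski-constructible \'etale spaces, indexed by the components of $G^\circ[p^\infty]$. Let $F_1\subseteq F$ be the union of all open subspaces that are Zariski-constructible \'etale-locally on $X$.

The image of a Zariski-constructible \'etale space in $F$ is Zariski-constructible, since $F$ is separated. So $F_1$ is a subgroup. Its stalks are $p$-power torsion and nilpotent of class at most $2$. Hence a subset of bounded size and exponent generates a finite subgroup with words of bounded length. As $X$ is quasi-compact, $F_1$ is a filtered union of locally Zariski-constructible subgroups.

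Any finite $\Aut(G^\circ)$-stable set of components of $G^\circ[p^\infty]$ defines a subspace of $F$ over all of $X$, and this subspace lies in $F_1$. By Lemma~\ref{l:orbits} for $G^\circ_C$, the group $F_1$ contains the torsion of $H_{\theta(v)}$ for every $v\in T(C)$.

\emph{Step 2: reduction to $F_1$.} Let $u$ be a $C$-point of $X$. The identity component $\B_u^\circ$ is central in $\B_u$. It is generated by the $H_{\theta(v_i)}$ for a basis $(v_i)$ of $T_u$, because these generate a connected open subgroup that surjects onto $T_u$. So $\B_u^\circ\cap F_u\subseteq F_{1,u}$. The \'etale sheaf $\B/F_1$ on $T$ therefore has a section over $T_u$ through the identity.

The same holds over $\Spa(C,C^+)$ for any $C^+$. Indeed, over a polydisc in the fibre, $\B$ is a disjoint union of finite \'etale covers, and these do not depend on $C^+$. By quasi-compactness, the section over such a polydisc spreads out to an \'etale neighbourhood in $X$. Sections through the identity are unique, since polydiscs are connected and $\B/F_1$ is locally constant on geometric fibres. So they glue to a section over $T$. Its preimage $\B_1\subseteq\B$ is open with fibres $\B_u^\circ F_{1,u}$. It is thus a subgroup that surjects onto $T$ with kernel $F_1$.

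\emph{Step 3: commutativity.} We claim that one power $p^N$ kills all commutators in $\B_1$. As $\B_u^\circ$ is central, it suffices to treat $F_1$. By quasi-compactness we may work over a connected affinoid $U$ as above. Let $\eta$ be a geometric point over a Shilov point of $U$.

At $\eta$, the commutator is a bimultiplicative pairing on the image of $F_{1,\eta}$ in $F^{\ad}_\eta$. This image embeds into some $(\Q_p/\Z_p)^k$, so it becomes divisible after multiplication by some $p^N$. A pairing between a divisible group and a torsion group is trivial. So the claim holds at $\eta$. Every connected component of $F_1\times_UF_1$ has a point over $\eta$, by constructibility. The locus where $[g,g']^{p^N}=1$ is open and closed, so the claim follows.

Hence $a\mapsto a^{p^{N+1}}$ is an \'etale endomorphism of $\B_1$ with commutative image $\A$. The open subgroup $\A$ surjects onto $T$, and the kernel is the image of $F_1$. So $\A$ is a constructible cover, and all objects for $BG$ are exponentiable.

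Finally, let $\Y=[Y/G]$. An object for $\Y$ has an underlying $G$-torsor, on which a constructible cover $\A$ acts. Since $Y$ is separated, the subgroup of $\A$ that acts on the given object is Zariski-closed. For objects of $\Y(X_\vv)$, we see this after twisting locally by $Q_U^{-1}$. By Lemma~\ref{l:interior} the object is exponentiable, and Theorem~\ref{t:general} finishes the proof.
\end{proof}

\section{A counter-example}
We now prove Theorem~\ref{t:counter}. The obstruction comes from differential forms that are not closed. We trivialise Tate twists. For $\G_m$, the canonical Higgs field is, up to sign, the map $\HTlog\colon\Pic_\vv(U)\to\Omega^1(U)$ of \cite{H1}. Its kernel is the analytic Picard group, and on the affine plane its image consists exactly of the closed forms \cite[Theorems 1.3 and 1.8]{H1}.

\begin{Lemma}\label{l:closed}
Let $\omega$ be a $1$-form on the closed unit bidisc $D$. If $t\omega$ lies in the image of $\HTlog$ for all $t\in K$, then $d\omega=0$.
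\end{Lemma}
\begin{proof}
The image is a subgroup $I\subseteq\Omega^1(D)$ that contains the constant forms. It is open. To see this, choose a toric chart and push out $D_\infty$ along $\exp\circ\rho$ for $\rho\in\Hom_{\mathrm{cts}}(\Delta,p^2\O^+(D))$.

Suppose that $d\omega\ne0$. After a translation, $d\omega$ does not vanish at the origin. The pullback of $\omega$ along multiplication by a small $a\in K^\times$ is $a\omega_0+a^2\omega_1+O(a^3)$. Here $\omega_0$ is constant, $\omega_1$ has linear coefficients, and $d\omega_1\neq0$. Taking $t=c/a^2$ and letting $a\to0$, we find $c\omega_1\in I$ for every $c\in K$.

By rescaling, $\omega_1$ comes from a v-line bundle on each closed bidisc around the origin. These bundles are unique up to isomorphism, as bidiscs have trivial Picard group. So they glue along an increasing sequence of bidiscs to a v-line bundle on the affine plane. This contradicts $d\omega_1\ne0$.
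\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:counter}]
\emph{The surface.} Let $E$ be a quartic CM field in which $p$ splits completely. Take a hermitian space of rank $3$ over $E$ with signatures $(2,1)$ and $(3,0)$. At neat level, a connected component $X_0$ of the associated PEL Shimura variety is a compact quotient of the complex $2$-ball. It is a smooth projective surface over $\overline\Q\subseteq K$ with ample canonical bundle. It carries a polarised abelian scheme $A$ of relative dimension $6$.

For a suitable embedding of $E$, the corresponding rank $3$ summand of $H^1_{\mathrm{dR}}(A/X_0)$ has a Hodge subbundle $M$ of rank $1$. The quotient $N$ is a direct summand of $\Lie A^\vee\cong\Lie A$. The period map identifies the universal cover with the ball in $\mathbb P^2$, so the Kodaira--Spencer map is an isomorphism $T\otimes M\isom N$. The bundle $M\otimes\det N$ is flat. Hence the canonical bundle is numerically equivalent to $M^{\otimes3}$, and $M$ is ample.

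Extract roots of two independent sections of a power of $M$, and resolve singularities. This gives a connected smooth projective surface $X$, generically finite over $X_0$, and sections $s_0,s_1\in H^0(X,M)$ with $f=s_1/s_0$ non-constant. By Kodaira--Spencer, they define Higgs fields $\theta_0$ and $\theta_1=f\theta_0$ in $H^0(X,\Lie A\otimes\Omega^1_X)$. The map $\theta_0\colon T\to\Lie A$ is generically injective.

\emph{The group.} We may choose $X_0$ to contain the special point given by an orthogonal basis of the hermitian space. Its abelian variety is isogenous to a product of abelian surfaces with CM by $E$. It has good ordinary reduction, since $p$ splits completely in $E$. Consider the tube of this reduction in the Siegel moduli space. Over the tube, the formal group of the universal abelian scheme is a split formal torus.

The preimage of the tube in $X$ is a non-empty open subspace. So it contains a closed bidisc $D_1$ on which $\theta_0$ is fibrewise injective, and $\wh\G_m^6\times D_1$ is an open subgroup of $A|_{D_1}$. Let $D\subseteq D_1$ be a concentric bidisc of smaller radius. Its closure $\overline D$ in $X$ lies in $D_1$. Put
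\[\mathcal G=A|_{X\setminus\overline D}\ \cup\ (\wh\G_m^6\times D_1)\ \subseteq\ A.\]
This is an open subgroup of $A$ with $\mathcal G|_D=\wh\G_m^6\times D$. Its logarithm is \'etale and surjective, since this holds for both pieces.

\emph{The obstruction.} Write $\theta_0|_D=(\omega_1,\dots,\omega_6)$ in the standard basis of $\Lie\wh\G_m^6$. The forms $\omega_i$ generate $\Omega^1_D$. Suppose that all multiples of $\theta_0$ and $\theta_1$ come from $\mathcal G$-torsors on $X_\vv$. Restrict these torsors to $D$ and push them out along the six projections to $\G_m$. By Lemma~\ref{l:closed}, all $\omega_i$ and all $f\omega_i$ are closed. Thus $df\wedge\omega_i=0$ for all $i$, and so $df=0$ on $D$. This is impossible, because $f$ is not constant.
\end{proof}

\end{document}
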